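\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}
\usepackage{microtype}
\allowdisplaybreaks[1]
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{remark}\newtheorem*{remark}{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\Pj}{\mathbb P}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\W}{\mathcal W}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\Bes}[1]{\dot B^{-1}_{\infty,#1}}
\newcommand{\norm}[2]{\left\|#1\right\|_{#2}}
\newcommand{\wt}{\widetilde}
\begin{document}

\title{\Large\bfseries Global existence and non-uniqueness of smooth solutions\\
to the incompressible Navier--Stokes equations\\
for all data in $\dot B^{-1}_{\infty,q}$, $q>2$}
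\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\hrule

\begin{abstract}
We consider the Navier--Stokes equations on $\T^d$, $d\ge2$.
For $2<q<\infty$ we prove that every mean-zero divergence-free datum in
$\Bes q$, of any size, has continuum many global mild solutions in
$C([0,\infty);\Bes q)\cap C^\infty((0,\infty)\times\T^d)$.
For $q=\infty$ the same holds in the closure of the smooth fields.
Non-uniqueness in this class was known for a dense set of data, locally in
time, and existence for all data was known below the critical regularity $-1$.
In spite of norm inflation, a global solution can be selected so as to depend
continuously on the datum. For $1\le q\le2$, by contrast, a generic datum has
no solution in this class, even for a short time.
We then locate the threshold exactly: for slowly varying $\kappa$, a nonzero
solution with zero datum and $\|u(t)\|_{L^\infty}\le\kappa(t)t^{-1/2}$ exists
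if and only if $\int_0^1\kappa(t)^2\,dt/t=\infty$.
Finally, we characterize the initial data of square-integrable weak solutions.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents
\clearpage

\section{Introduction}

Let $d\ge2$ and $\T^d=\mathbb R^d/(2\pi\mathbb Z)^d$. Our subject is the
Cauchy problem for the incompressible Navier--Stokes equations
\begin{equation}\label{eq:NS}
\begin{cases}
\partial_tu-\Delta u+\diver(u\otimes u)+\nabla p=0,\\
\diver u=0,
\end{cases}
\end{equation}
with velocity $u$ and pressure $p$. The rescaling
$u\mapsto\lambda u(\lambda^2t,\lambda x)$ singles out the index $s=-1$ among
the Besov spaces $\dot B^s_{\infty,q}$. We ask which data admit a solution,
and how many, in the critical class
\begin{equation}\label{eq:class}
C([0,T];\Bes q(\T^d))\cap C^\infty((0,T]\times\T^d).
\end{equation}

Data of finite energy have global weak solutions by the work of
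Leray~\cite{Leray} and Hopf~\cite{Hopf}. Without the energy inequality, weak
solutions are not unique, as Buckmaster and Vicol~\cite{BV} showed by convex
integration. Cheskidov and Luo~\cite{CL} reached $L^r_tL^\infty_x$ for all
$r<2$, whereas $L^2_tL^\infty_x$, an endpoint of the
Ladyzhenskaya--Prodi--Serrin scale, is a uniqueness class. For non-uniqueness
of three-dimensional Leray--Hopf solutions we refer to \cite{ABC} in the
forced case and to the preprints \cite{HWY,HQSZ} in the unforced case.

The theory of mild solutions in critical spaces, begun in \cite{FK,Kato},
extends as far as small data in $\mathrm{BMO}^{-1}$, by the theorem of Koch
and Tataru~\cite{KT}; see Miura~\cite{Miura} for a related uniqueness
theorem. The spaces $\Bes q$ with $q>2$ lie outside this theory. There the
classical solution map is ill behaved, by results of Bourgain and
Pavlovi\'c~\cite{BP}, Germain~\cite{Germain} and Yoneda~\cite{Yoneda}.
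Wang~\cite{Wang} found norm inflation for $q\le2$ as well. If smoothness at
positive times is not required, mild solutions fail to be unique in many
Besov spaces \cite{Fujii,CH1}.

Non-uniqueness of solutions that are smooth for $t>0$ was obtained by
Coiculescu and Palasek~\cite{CP} for a specially designed datum in
$\mathrm{BMO}^{-1}(\T^3)$, and by Miao, Nie and Ye~\cite{MNY} on $\T^2$.
Three other works are closest to ours.
Cheskidov, Dai and Palasek~\cite{CDP} proved non-uniqueness from arbitrary
smooth data. Their solutions are weak-$*$ continuous in $\mathrm{BMO}^{-1}$
and blow up from the right at exactly the Type~I rate $t^{-1/2}$.
Cheskidov and Hou~\cite{CH2} constructed a global solution in
$C([0,\infty);X)\cap C^\infty((0,\infty)\times\T^d)$ for every datum in the
closure of the smooth fields in $X=B^{-s}_{p,q}$ or $F^{-s}_{p,q}$, under the
supercritical condition $s>1$.
For the critical class \eqref{eq:class}, Chen, Liu and Yin~\cite{CLY} proved
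uniqueness when $q\le2$. For $q>2$ they constructed, near every smooth datum,
a datum with two local solutions.

We show that for $q>2$ existence and non-uniqueness in \eqref{eq:class} hold
for every datum and globally in time. This replaces the dense set of
\cite{CLY} by the whole space, and it reaches the endpoint $s=1$ of
\cite{CH2} in the spaces $B^{-s}_{\infty,q}$. We also show that this endpoint
statement is false for $q\le2$.

\subsection{Main results}

A vector field is \emph{solenoidal} if it is real, mean-zero and
divergence-free. Let $E_q$ be the closure of the smooth solenoidal fields in
$\Bes q$. For $q<\infty$ it consists of all solenoidal elements of $\Bes q$,
and for every $q$ it contains the datum of any solenoidal solution in
\eqref{eq:class}.

A \emph{classical solution} on $[0,T]$ is a solenoidal solution of
\eqref{eq:NS} that is smooth on $[0,T]\times\T^d$. A \emph{smooth solution
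with datum $u_0$} is a solenoidal solution in $C^\infty((0,T]\times\T^d)$
such that $u(t)\to u_0$ in $\mathcal D'$ as $t\downarrow0$. It satisfies
\begin{equation}\label{eq:mild}
u(t)=e^{t\Delta}u_0-\int_0^te^{(t-s)\Delta}\Pj\diver(u\otimes u)(s)\,ds,
\end{equation}
where the integral is the limit in $C^\infty(\T^d)$ of the integrals over
$(\tau,t)$ as $\tau\downarrow0$. This follows from Duhamel's formula started
at time $\tau$.

\begin{theorem}[Existence and non-uniqueness for every datum]\label{thm:main}
Let $d\ge2$, $2<q\le\infty$, $u_0\in E_q$ and $\varepsilon>0$. Let $U$ be any
classical solution on an interval $[0,T]$. Then there are continuum many
smooth solutions $u$ with datum $u_0$ that belong to \eqref{eq:class} and
satisfy, for $0<t\le T$,
\begin{align}
\norm{u(t)-U(t)}{\Bes q}&\le\norm{u_0-U(0)}{\Bes q}+\varepsilon,
\label{eq:main-besov}\\
\norm{u(t)-U(t)}{L^\infty}&\le\frac{\varepsilon}{\sqrt{t\log(e+1/t)}}.
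\label{eq:main-sup}
\end{align}
For $U=0$ the interval $[0,T]$ may be replaced by $[0,\infty)$.
The solutions can be chosen so that the integral in \eqref{eq:mild} converges
absolutely in $\Bes q$.
\end{theorem}

\begin{theorem}[Continuous selection and generic non-existence]\label{thm:dichotomy}
Let $d\ge2$.
\begin{enumerate}
\item[\rm(a)] If $2<q\le\infty$, there is a continuous map
$\mathcal S:E_q\to C_b([0,\infty);E_q)$ such that $\mathcal S(u_0)$ is a
global smooth solution with datum $u_0$, for every $u_0\in E_q$.
\item[\rm(b)] If $1\le q\le2$, the data that admit a solution in
\eqref{eq:class} for some $T>0$ form a meagre subset of $E_q$.
\end{enumerate}
\end{theorem}

The exponent $q=2$ reflects a finer threshold. A \emph{gauge} is a bounded
continuous function $\kappa:(0,\infty)\to(0,\infty)$ such that
\begin{equation}\label{eq:gauge}
\kappa(t)\le C_\kappa\max\{t/s,s/t\}^{1/8}\kappa(s),\qquad s,t>0.
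\end{equation}
It is \emph{divergent} if $\int_0^1\kappa(t)^2\,dt/t=\infty$. Given
$\varepsilon>0$, consider for $0<t\le T$ the bounds
\begin{align}
\norm{u(t)}{L^\infty}&\le\varepsilon\,\kappa(t)\,t^{-1/2},\label{eq:time-bound}\\
\|\dot\Delta_ju(t)\|_{L^\infty}&\le\varepsilon\,\kappa(4^{-j})\,2^j
\qquad(j\ge0).\label{eq:frequency-bound}
\end{align}

\begin{theorem}[The exact threshold]\label{thm:threshold}
Let $d\ge2$, let $\kappa$ be a gauge, and let $T,\varepsilon\in(0,\infty)$.
\begin{enumerate}
\item[\rm(a)] If $\kappa$ is divergent, every solenoidal distribution $u_0$
is the datum of continuum many smooth solutions satisfying
\eqref{eq:time-bound}. For $u_0=0$ they can be chosen to satisfy
\eqref{eq:frequency-bound} too.
\item[\rm(b)] If $\kappa$ is not divergent, a smooth solution with datum $0$
that satisfies either \eqref{eq:time-bound} or \eqref{eq:frequency-bound}
vanishes identically.
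\end{enumerate}
\end{theorem}

A \emph{weak solution} with datum $u_0$ is a solenoidal
$u\in L^2((0,T)\times\T^d)$ such that
\begin{equation}\label{eq:weak}
\langle u_0,\psi(0)\rangle+\int_0^T\!\!\int_{\T^d}
\bigl(u\cdot(\partial_t\psi+\Delta\psi)+u\otimes u:\nabla\psi\bigr)\,dx\,dt=0
\end{equation}
for all divergence-free $\psi\in C_c^\infty([0,T)\times\T^d)$. Let $\W$ be
the space of fields $f=\Pj\diver R$ with $R\in L^1(\T^d)$ a symmetric matrix
field, normed by the infimum of $\norm R{L^1}$.

\begin{theorem}[Weak solutions]\label{thm:weak}
A solenoidal distribution $u_0$ is the datum of a weak solution for some
$T>0$ if and only if $u_0\in\W$. For such data, the solutions in
Theorem~\ref{thm:main} (without its last sentence) and in
Theorem~\ref{thm:threshold}{\rm(a)} can be chosen to be weak solutions.
\end{theorem}

\begin{remark}
If $u_0$ is smooth, the solutions built for Theorem~\ref{thm:main} belong to
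\eqref{eq:class}, with absolute convergence in \eqref{eq:mild}, for all $q>2$
at once. By \eqref{eq:main-sup} they also lie in the Lorentz spaces
$L^{2,q}(0,T;L^\infty)$, $q>2$. Thus the case $u_0=U(0)$ contains
\cite[Theorem~1]{CLY}, with no perturbation of the datum and no shortening of
the time interval. For solenoidal $u_0\in\Bes\infty\setminus E_\infty$,
continuity at $t=0$ is impossible, but we still obtain global smooth
solutions with $\sup_t\|u(t)\|_{\Bes\infty}\le\|u_0\|_{\Bes\infty}+\varepsilon$.
\end{remark}

\begin{remark}
Combined with \cite[Theorem~2]{CLY}, Theorems~\ref{thm:main}
and~\ref{thm:dichotomy} give a dichotomy in the class \eqref{eq:class}. For
$q\le2$, uniqueness always holds and existence generically fails. For $q>2$,
existence always holds and uniqueness always fails. There is no conflict with
\cite{BP,Yoneda}, because $\mathcal S(u_0)$ need not be the classical solution
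when $u_0$ is smooth. We claim no energy inequality from $t=0$, and our
results say nothing about global regularity of classical solutions.
\end{remark}

\begin{remark}
Every periodic distribution lies in some $H^{-s}$, so the bare existence of a
smooth solution in Theorem~\ref{thm:threshold}(a) is covered by \cite{CH2}.
The point here is the optimal bound. The gauge
$(\log(e+1/t))^{-1/2}(\log\log(e^e+1/t))^{-\alpha}$, for example, permits
non-uniqueness from the zero datum exactly when $\alpha\le1/2$. In
particular, the instantaneous blow-up of \cite{CDP} can occur for weak
solutions at rates strictly below Type~I.
\end{remark}

\subsection{Main ideas}

The self-interaction of a decaying high-frequency wave changes the low
frequencies of a solution in a very short time. This effect, and the gain for
$q>2$ from spreading the wave over many frequencies, go back to
\cite{BP,Yoneda}. Modulated waves that cancel a prescribed field were used in
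\cite{CP}, and were combined with frequency spreading in \cite{CLY}, from
which we also take the weight $t^{1/4}$ for the perturbations. From
\cite{CDP} we take the idea that each wave can be created by the next one, so
that no wave appears in the datum. From \cite{CH2} we take the idea of using
such a cascade to remove a rough datum.

Our scheme is built from exact classical solutions and, as in Nash's
construction~\cite{Nash}, adds one rank-one stress at a time. Given a
classical solution $U$ and $h=\Pj\diver(a^2\eta\otimes\eta)$, we find a
classical solution
\[
\wt U=U+\theta(t)h+w+\omega,\qquad
\theta(t)=\sum_{j\ge J}c_j^2e^{-2\lambda_j^2t},\qquad\sum_jc_j^2=1.
\]
Here $w$ is a modulated shear flow with frequencies $\lambda_j\sim2^j$ and
coefficients $c_j$. All its modes are parallel, so they do not interact at
leading order; this is the cancellation behind Mikado flows~\cite{DS}.
Consequently $\omega$ is $O(2^{-J/2})$ in subcritical norms, \emph{uniformly
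in the coefficients and in their number}. No large gaps between frequencies
are needed, and we can take $c_j$ to be an arbitrarily small multiple of
$\kappa(4^{-j})$ on a long block of indices. This is possible exactly when
$\kappa$ is divergent.

Repeating the step, we change the datum successively to mollifications $f_k$
of $u_0$ (say $U=0$), each time removing the initial value of the previous
waves. The resulting decay factors $\Theta_k$ are ordered, and the limit is
\[
u(t)=\sum_{k\ge1}\bigl(\Theta_k(t)-\Theta_{k+1}(t)\bigr)f_k+r(t),
\]
with $r$ small. The sum is a convex combination of $0$ and the $f_k$, which
gives continuity and \eqref{eq:main-besov} with no loss of regularity. The
conditions imposed on $(c_j^2)$ are convex, so a partition of unity, used as
in \cite{Michael}, makes the construction continuous in $u_0$.

Sections~\ref{sec:principal} and~\ref{sec:perturbation} treat the principal
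parts and the perturbations, and Section~\ref{sec:iteration} the iteration.
The four theorems are deduced in Section~\ref{sec:proofs}. Two appendices
collect algebraic identities and standard analytic facts.

\paragraph{Notation.}
Tori carry normalized Lebesgue measure, $\Pj$ is the Leray projection, and
$(\diver G)_r=\sum_s\partial_sG_{rs}$. Fix a smooth radial $\mathfrak m\ge0$
supported in $\{1/2\le|n|\le2\}$ with $\sum_{j\ge0}\mathfrak m(2^{-j}n)=1$
for $|n|\ge1$. Let $\dot\Delta_j$ have symbol $\mathfrak m(2^{-j}n)$, and for
mean-zero $f$ put
$\|f\|_{\Bes q}=\|(2^{-j}\|\dot\Delta_jf\|_{L^\infty})_{j\ge0}\|_{\ell^q}$.
For a gauge $\kappa$ and $T>0$, put $\kappa_j=\kappa(4^{-j})$ and
\[
\norm f{B_\kappa}=\sup_{j\ge0}\frac{\|\dot\Delta_jf\|_{L^\infty}}{2^j\kappa_j},
\qquad
\norm zZ=\sup_{0\le t\le T}\norm{z(t)}{B_\kappa},
\qquad
\norm uY=\sup_{0<t\le T}\frac{\sqrt t\,\norm{u(t)}{L^\infty}}{\kappa(t)}.
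\]
By \eqref{eq:gauge}, $\kappa$ is divergent if and only if
$\sum_j\kappa_j^2=\infty$, and
\begin{equation}\label{eq:gauge-lower}
2^{-j/2}\le C\kappa_j,\qquad t^{1/4}\le C_T\,\kappa(t)\quad(0<t\le T).
\end{equation}
For solenoidal $f$, the symmetric field
$\mathcal Rf=\nabla\Delta^{-1}f+(\nabla\Delta^{-1}f)^{\mathsf T}$ has
divergence $f$. Hence
\begin{equation}\label{eq:H-W}
\norm f\W\le C\norm f{\dot H^{-1}}.
\end{equation}
Constants $C$ depend at most on $d$, $q$ and $\kappa$.

\section{Construction of the principal parts}\label{sec:principal}

Fix a gauge $\kappa$, a classical solution $U$ on $[0,T]$, a real amplitude
$a\in C^\infty(\T^d)$, and one of the pairs $(\eta,\xi)$ of
Lemma~\ref{lem:geometry}. Thus $|\eta|=1$, $\xi\in\mathbb Z^d$,
$1\le|\xi|\le\sqrt2$ and $\eta\cdot\xi=0$. Put
\[
\zeta=\xi/|\xi|,\qquad A=\eta\otimes\zeta-\zeta\otimes\eta,\qquad
h=\Pj\diver(a^2\eta\otimes\eta),
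\]
and write $\partial_\eta,\partial_\zeta$ for directional derivatives.
Constants $K$ may depend on $d$, $\kappa$, $T$ and on upper bounds for
$\norm U{L^\infty_{t,x}}$ and $\norm a{C^{d+3}}$. They never depend on the
level $J$ or the profile $c$ introduced next.

\subsection{Shear profiles}

A \emph{profile of level} $J\in\mathbb N$ is a finitely supported real
sequence $c=(c_j)$ with $c_j=0$ for $j<J$ and $\sum_jc_j^2=1$. We always
write
\[
\beta=2^{-J/2},
\]
and we call $c$ \emph{flat of level $J$} if in addition
$|c_j|\le\beta\kappa_j$ for all $j$. Such a profile is also flat of every
lower level. If $\kappa$ is divergent, flat profiles of every level exist:
choose $J'$ with $S^2=\sum_{j=J}^{J'}\kappa_j^2\ge2^J$ and take
$c_j=\kappa_j/S$ for $J\le j\le J'$.

With $\lambda_j=2^j|\xi|$, define
\begin{equation}\label{eq:profile}
\Phi=2\sum_jc_je^{-\lambda_j^2t}\sin(2^j\xi\cdot x),\qquad
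\phi=\partial_\zeta\Phi,\qquad
\theta(t)=\sum_jc_j^2e^{-2\lambda_j^2t}.
\end{equation}
Then $(\partial_t-\Delta)\Phi=0$, and $\theta$ decreases from $\theta(0)=1$.
If the level of a second profile exceeds every index in the support of $c$,
then its frequencies exceed those of $c$, whichever pair $(\eta,\xi)$ it is
used with. Its decay factor $\wt\theta$ therefore satisfies
\begin{equation}\label{eq:order}
0\le\wt\theta(t)\le\theta(t)\le1,\qquad t\ge0.
\end{equation}

\begin{lemma}[Profile estimates]\label{lem:profile}
There is a smooth function $\Psi$ of $t$ and $\xi\cdot x$, periodic in $x$,
with $\phi^2=-\theta'+\partial_\zeta\Psi$, and for $t>0$
\begin{equation}\label{eq:profile-bounds}
\theta+\norm\Phi{L^\infty}\le C\beta t^{-1/4},\quad
\norm\phi{L^\infty}+\norm\Psi{L^\infty}\le C\beta t^{-3/4},\quad
\norm\phi{L^\infty}\le C\norm c{\ell^\infty}t^{-1/2}.
\end{equation}
If $c$ is flat, then $\norm\phi Y\le C\beta$.
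\end{lemma}

\begin{proof}
Since $1\le\beta2^{j/2}$ for $j\ge J$, \eqref{eq:dyadic-sum} gives
\[
\sum_{j\ge J}e^{-4^jt}\le C\beta t^{-1/4},\qquad
\sum_{j\ge J}2^je^{-4^jt}\le C\min\{t^{-1/2},\beta t^{-3/4}\}.
\]
As $|c_j|\le1$, the bounds for $\theta,\Phi,\phi$ follow. With
$y=\zeta\cdot x$,
\[
\phi^2=2\sum_{j,k}c_jc_k\lambda_j\lambda_ke^{-(\lambda_j^2+\lambda_k^2)t}
\bigl[\cos((\lambda_j-\lambda_k)y)+\cos((\lambda_j+\lambda_k)y)\bigr].
\]
The terms of frequency zero add up to $-\theta'$. Every other frequency has
modulus at least $\frac12\max\{\lambda_j,\lambda_k\}$. Integrating these
terms in $y$ defines $\Psi$, and
\[
\norm\Psi{L^\infty}\le C\sum_{j\ge k\ge J}2^ke^{-4^kt}e^{-4^jt}
\le Ct^{-1/2}\beta t^{-1/4}.
\]
For a flat profile, \eqref{eq:gauge} and \eqref{eq:dyadic-sum} give
\[
\sqrt t\,\norm\phi{L^\infty}
\le C\beta\kappa(t)\sum_{j\ge0}\bigl[(4^jt)^{3/8}+(4^jt)^{5/8}\bigr]e^{-4^jt}
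\le C\beta\kappa(t).\qedhere
\]
\end{proof}

\subsection{Principal parts}

The wave $w$ and the principal part $v$ are
\begin{equation}\label{eq:principal}
w=\diver(a\Phi A)=a\phi\,\eta+\Phi A\nabla a,\qquad v=\theta h+w.
\end{equation}
Both are smooth up to $t=0$. They are solenoidal because $A$ is
antisymmetric.

\begin{proposition}[Principal parts]\label{prop:principal}
For every profile of level $J$ and every $l\ge0$,
\begin{align}
\norm{v(t)-a\phi(t)\eta}{L^\infty}&\le K\beta t^{-1/4}\qquad(t>0),
\label{eq:v-sup}\\
2^{-l}\|\dot\Delta_lw(t)\|_{L^\infty}
&\le C\norm a{L^\infty}\sum_{|j-l|\le2}|c_j|+K\beta2^{-l/2}\qquad(t\ge0),
\label{eq:w-block}\\
\norm{w(0)}\W&\le C\norm a{L^{4/3}}+K\beta.\label{eq:w-W}
\end{align}
If $a\not\equiv0$, then $w(0)\ne0$.
\end{proposition}

\begin{proof}
The first bound follows from \eqref{eq:principal} and
\eqref{eq:profile-bounds}. By Bernstein's inequality,
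\[
2^{-l}\|\dot\Delta_lw\|_{L^\infty}
\le C\sum_{j\ge J}\sum_\pm|c_j|\,
\|\dot\Delta_l(ae^{\pm i2^j\xi\cdot x})\|_{L^\infty}.
\]
The norms on the right are at most $C\norm a{L^\infty}$. If $|j-l|\ge3$, the
points $\pm2^j\xi$ are at distance at least $2^{\max\{j,l\}-2}$ from the
support of the symbol of $\dot\Delta_l$. The norm is then at most
\[
\sum_{|n|\ge2^{\max\{j,l\}-2}}|\widehat a(n)|\le K2^{-\max\{j,l\}}
\le K2^{-j/2}2^{-l/2}.
\]
Summation over $j\ge J$ proves \eqref{eq:w-block}.

For \eqref{eq:w-W} we work at $t=0$. We have $\Phi\zeta=\nabla\Phi_1$ with
$\Phi_1=-2\sum_jc_j\lambda_j^{-1}\cos(2^j\xi\cdot x)$, and
$\norm{\Phi_1}{L^\infty}\le C\beta$. Write $A=\Sigma-2\zeta\otimes\eta$,
where $\Sigma=\eta\otimes\zeta+\zeta\otimes\eta$. Since
$\diver(a\Phi\,\zeta\otimes\eta)=(\partial_\eta a)\nabla\Phi_1$ and
$\Pj\nabla=0$,
\[
w(0)=\Pj\diver(a\Phi\Sigma)+2\Pj(\Phi_1\nabla\partial_\eta a).
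\]
The last term is solenoidal, with $L^2$ norm at most $K\beta$, so
\eqref{eq:H-W} applies to it. A nonzero integer has a bounded number of
representations $\pm2^j\pm2^k$, so Parseval's identity for $\Phi^2$ gives
$\norm\Phi{L^4}\le C$. Hence $\norm{a\Phi}{L^1}\le C\norm a{L^{4/3}}$, and
\eqref{eq:w-W} follows.

Finally, suppose $w(0)=0$. Then $\partial_\zeta(a\Phi)=\eta\cdot w=0$ at
$t=0$. Every line in $\mathbb R^d$ parallel to $\zeta$ meets the hyperplane
$\xi\cdot x=0$, where $\Phi=0$. Thus $a\Phi(0)=0$. Since $\Phi(0)$ is a
nonzero trigonometric polynomial, $a=0$.
\end{proof}

\subsection{Residual estimates}

\begin{proposition}[Residual estimate]\label{prop:residual}
There is a smooth tensor $F$ with
\[
(\partial_t-\Delta)v+\Pj\diver(U\otimes v+v\otimes U+v\otimes v)=\Pj\diver F,
\qquad\norm{F(t)}{L^\infty}\le K\beta t^{-3/4}
\]
for $0<t\le T$.
\end{proposition}

\begin{proof}
Lemmas~\ref{lem:profile} and~\ref{lem:shear} give
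\begin{equation}\label{eq:cancel}
\Pj\diver(a^2\phi^2\eta\otimes\eta)
=-\theta'h-\Pj\diver\bigl(\Psi\,\eta\otimes A\nabla(a^2)\bigr).
\end{equation}
Because $\Phi$ solves the heat equation,
\[
(\partial_t-\Delta)v=\theta'h
-\diver\bigl(\theta\nabla h+(2\phi\,\partial_\zeta a+\Phi\Delta a)A\bigr),
\]
and $\Pj$ acts as the identity on the last term. The terms $\theta'h$ cancel,
so we may take
\begin{align*}
F={}&-\theta\nabla h-(2\phi\,\partial_\zeta a+\Phi\Delta a)A
-\Psi\,\eta\otimes A\nabla(a^2)\\
&+U\otimes v+v\otimes U+\bigl(v\otimes v-a^2\phi^2\eta\otimes\eta\bigr).
\end{align*}
By \eqref{eq:profile-bounds} and \eqref{eq:v-sup}, the last bracket is at
most $K\beta t^{-1/4}(t^{-1/2}+\beta t^{-1/4})$, and every other term is at
most $K\beta(t^{-1/4}+t^{-3/4})$. As $t\le T$, the claim follows.
\end{proof}

\section{Construction of the perturbations}\label{sec:perturbation}

We keep the notation of Section~\ref{sec:principal} and abbreviate
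$L^2((0,T)\times\T^d)$ to $L^2_{t,x}$.

\begin{proposition}[One direction]\label{prop:step}
There are $\varepsilon_*=\varepsilon_*(d)>0$ and $J_0$, the latter depending
on the same quantities as $K$, with the following property. Let $c$ be a
profile of level $J\ge J_0$ with
$\norm a{L^\infty}\norm c{\ell^\infty}\le\varepsilon_*$. Then the classical
solution $\wt U$ with datum $U(0)+h+w(0)$ exists on $[0,T]$, and
\begin{gather}
\|\wt U(t)-U(t)-a\phi(t)\eta\|_{L^\infty}\le K\beta t^{-1/4},\label{eq:step-sup}\\
\Pj\diver(\wt U\otimes\wt U-U\otimes U)=-\theta'h+\Pj\diver G,\qquad
\norm{G(t)}{L^\infty}\le K\beta t^{-3/4},\label{eq:step-nonlinear}\\
\|\wt U\|_{L^2_{t,x}}^2\le\norm U{L^2_{t,x}}^2+\norm a{L^2}^2+K\beta.
\label{eq:step-L2}
\end{gather}
Every flat profile of level $J\ge J_0$ satisfies the hypothesis, and then
$z=\wt U-U-\theta h$ obeys
\begin{equation}\label{eq:step-flat}
\norm zZ+\|\wt U-U\|_Y\le K\beta,\qquad z(0)=w(0).
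\end{equation}
\end{proposition}

\begin{proof}
On the part of $[0,T]$ where $\wt U$ exists, put $\omega=\wt U-U-v$. Then
$\omega(0)=0$, and Proposition~\ref{prop:residual} gives
\[
\omega(t)=-\int_0^te^{(t-s)\Delta}\Pj\diver H(s)\,ds,\qquad
H=F+(U+v)\otimes\omega+\omega\otimes(U+v)+\omega\otimes\omega.
\]
For $L\ge1$ let $y(t)=\sup_{0\le s\le t}e^{-Ls}s^{1/4}\norm{\omega(s)}{L^\infty}$.
This function is continuous and $y(0)=0$. By \eqref{eq:profile-bounds} and
\eqref{eq:v-sup}, $\sqrt s\,\norm{v(s)}{L^\infty}\le C\varepsilon_*+K\beta$.
Splitting the integrals at $t/2$ shows that
\[
t^{1/4}\int_0^t(t-s)^{-1/2}s^{-3/4}\,ds\le C,\qquad
t^{1/4}\int_0^t(t-s)^{-1/2}e^{-L(t-s)}s^{-1/4}\,ds\le CL^{-1/2}.
\]
Thus \eqref{eq:heat-div} yields, with $C=C(d)$,
\[
y\le K\beta+\bigl(C\varepsilon_*+C\norm U{L^\infty_{t,x}}L^{-1/2}+K\beta\bigr)y
+CT^{1/4}e^{LT}y^2.
\]
Choose $\varepsilon_*$, $L$ and $J_0$ so that each term in the bracket is at
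most $1/6$. Then $y\le K_1\beta+K_2y^2$. Increase $J_0$ so that
$4K_1K_2\beta<1$. By continuity, $y$ never reaches $2K_1\beta$. Hence $\wt U$
stays bounded, so it exists on all of $[0,T]$, and
\[
\norm{\omega(t)}{L^\infty}\le K\beta t^{-1/4},\qquad
\norm{H(t)}{L^\infty}\le K\beta t^{-3/4}.
\]
Together with \eqref{eq:v-sup}, this proves \eqref{eq:step-sup}.

From \eqref{eq:step-sup} and \eqref{eq:profile-bounds} we obtain
\[
\|\wt U\otimes\wt U-U\otimes U-a^2\phi^2\eta\otimes\eta\|_{L^\infty}
\le K\beta t^{-3/4}.
\]
Now \eqref{eq:cancel} gives \eqref{eq:step-nonlinear}. Taking the trace and
integrating gives \eqref{eq:step-L2}, because
\[
\int_0^T\!\!\int_{\T^d}a^2\phi^2
=(1-\theta(T))\norm a{L^2}^2-\int_0^T\!\!\int_{\T^d}\Psi\,\partial_\zeta(a^2)
\le\norm a{L^2}^2+K\beta.
\]

A flat profile has $\norm c{\ell^\infty}\le\beta\sup\kappa$, so it satisfies
the hypothesis after a further increase of $J_0$. We have $z=w+\omega$, and
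\eqref{eq:heat-block} gives
\[
2^{-l}\|\dot\Delta_l\omega(t)\|_{L^\infty}
\le K\beta\int_0^te^{-\gamma4^l(t-s)}s^{-3/4}\,ds\le K\beta2^{-l/2};
\]
for the last inequality, treat $s\le4^{-l}$ and $s>4^{-l}$ separately. With
\eqref{eq:w-block}, \eqref{eq:gauge} and \eqref{eq:gauge-lower}, this proves
$\norm zZ\le K\beta$. The bound in $Y$ follows from \eqref{eq:step-sup},
\eqref{eq:gauge-lower} and $\norm\phi Y\le C\beta$.
\end{proof}

We next cycle many times through the $D=d^2$ directions of
Lemma~\ref{lem:geometry}, so that they all act with nearly the same decay
factor.

\begin{proposition}[All directions]\label{prop:stage}
Let $\kappa$ be divergent, let $U$ be a classical solution on $[0,T]$, and
let $\delta,\Lambda>0$. Let $a_1,\dots,a_D$ be smooth real functions, none
identically zero, and put $h_i=\Pj\diver(a_i^2\eta_i\otimes\eta_i)$. There
are at least two different classical solutions on $[0,T]$ of the form
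\[
\wt U=U+\Theta(t)\sum_ih_i+z,
\]
where $\Theta$ is a finite convex combination of functions $e^{-\lambda t}$
with rates $\lambda\ge\Lambda$, such that:
\begin{enumerate}
\item[\rm(a)] $\norm zZ+\|\wt U-U\|_Y\le\delta$;
\item[\rm(b)] $\Pj\diver(\wt U\otimes\wt U-U\otimes U)
=\sum_i\mu_i(t)h_i+\Pj\diver G$, where $\norm{\mu_i}{L^1(0,T)}\le1$ and
$\norm{G(t)}{L^\infty}\le\delta t^{-3/4}$;
\item[\rm(c)] $\|\wt U\|_{L^2_{t,x}}^2\le\norm U{L^2_{t,x}}^2
+\sum_i\norm{a_i}{L^2}^2+\delta$ and
$\norm{z(0)}\W\le C\sum_i\norm{a_i}{L^{4/3}}+\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $n\in\mathbb N$ with $n^{-1}\sum_i\norm{h_i}{B_\kappa}\le\delta/2$.
Choose $J_1$ so that $4^{J_1}\ge\Lambda$ and so that, for each amplitude
$a_i$, the term $K\beta$ in \eqref{eq:w-W} is at most $\delta/D$ at level
$J_1$.

Apply Proposition~\ref{prop:step} once for each pair $(m,i)$, $1\le m\le n$,
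$1\le i\le D$, in lexicographic order. At step $(m,i)$ the background is the
solution produced by the preceding step, the direction is $(\eta_i,\xi_i)$,
and the amplitude is $n^{-1/2}a_i$. Take a flat profile $c^{m,i}$ whose level
exceeds $J_1$ and all indices used before. Since the background is already
fixed, we may take this level so large that the terms $K\beta$ in
\eqref{eq:step-nonlinear}--\eqref{eq:step-flat} are at most $\delta/(2nD)$.
The final solution is
\[
\wt U=U+\sum_i\Theta_ih_i+\sum_{m,i}z_{m,i},\qquad
\Theta_i=\frac1n\sum_{m=1}^n\theta_{m,i}.
\]
By \eqref{eq:order}, $\theta_{m,1}\ge\theta_{m,i}\ge\theta_{m+1,1}$, with the
convention $\theta_{n+1,1}=0$. Telescoping gives
$0\le\Theta_1-\Theta_i\le1/n$. Set
\[
\Theta=\Theta_1,\qquad
z=\sum_{m,i}z_{m,i}+\sum_i(\Theta_i-\Theta_1)h_i,\qquad\mu_i=-\Theta_i'.
\]
Summing \eqref{eq:step-nonlinear}--\eqref{eq:step-flat} proves (a), (b) and
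the first part of (c).

Since $\Theta_i(0)=1$, we have $z(0)=\sum_i\sum_mw_{m,i}(0)$. The profiles
have disjoint supports, so $n^{-1/2}\sum_mc^{m,i}$ is a profile of level
$J_1$. The wave with this profile and amplitude $a_i$ is exactly
$\sum_mw_{m,i}$. Thus \eqref{eq:w-W} gives the second part of (c).

Replacing the last profile by its negative preserves all these properties. It
changes the datum by $-2w_{n,D}(0)$, which is nonzero by
Proposition~\ref{prop:principal}.
\end{proof}

\section{The iteration}\label{sec:iteration}

Let $\kappa$ be divergent, $U$ a classical solution on $[0,T]$, $u_0$ a
solenoidal distribution and $0<\varepsilon\le1$. Given positive numbers
$s_k\to0$, put
\[
f=u_0-U(0),\qquad f_0=0,\qquad f_k=e^{s_k\Delta}f\quad(k\ge1).
\]
Start from $U_0=U$ and $z_0=0$. At stage $k\ge1$, choose
$0<\delta_k\le2^{-k-2}\varepsilon$ and define the smooth solenoidal field
\begin{equation}\label{eq:gk}
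g_k=f_k-f_{k-1}-z_{k-1}(0).
\end{equation}
Choose smooth amplitudes $a_{k,i}\not\equiv0$ such that
\begin{equation}\label{eq:admissible}
\wt g_k=\sum_i\Pj\diver(a_{k,i}^2\eta_i\otimes\eta_i)
\quad\text{satisfies}\quad\norm{\wt g_k-g_k}{B_\kappa}\le\delta_k.
\end{equation}
The standard amplitudes of $g_k$, defined in Lemma~\ref{lem:geometry}, are
one possible choice; they give $\wt g_k=g_k$. Apply
Proposition~\ref{prop:stage} to $U_{k-1}$ with $\delta=\delta_k$, and with
$\Lambda\ge k$ larger than all rates used at earlier stages. Let $U_k$ be one
of the two solutions it provides and $\Theta_k$ its decay factor. With
$z_k=z+\Theta_k(\wt g_k-g_k)$ we get
\begin{equation}\label{eq:recursion}
U_k=U_{k-1}+\Theta_kg_k+z_k,\qquad\norm{z_k}Z\le2\delta_k,\qquad
\norm{U_k-U_{k-1}}Y\le\delta_k,
\end{equation}
and $\Theta_k(0)=1$, $0\le\Theta_{k+1}(t)\le\Theta_k(t)\le e^{-kt}$.

\begin{proposition}[The limit]\label{prop:limit}
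The sequence $U_k$ converges in $Y$ to a smooth solution $u$ with datum
$u_0$. Moreover $\norm{u-U}Y\le\varepsilon$ and, for $0<t\le T$,
\begin{equation}\label{eq:representation}
u(t)=U(t)+\bar f(t)+r(t),\qquad
\bar f(t)=\sum_{k\ge1}\bigl(\Theta_k(t)-\Theta_{k+1}(t)\bigr)f_k,
\end{equation}
where $r\in C([0,T];B_\kappa)$, $r(0)=0$ and $\norm rZ\le\varepsilon$. If
$(f_k)$ is bounded in a Banach space $X\hookrightarrow\mathcal D'$, then
$\|\bar f(t)\|_X\le\sup_k\norm{f_k}X$. If $f_k\to f$ in $X$, then
$\bar f(t)\to f$ in $X$ as $t\downarrow0$.

Whatever rule is used to select amplitudes satisfying \eqref{eq:admissible},
the scheme produces continuum many different limits.
\end{proposition}

\begin{proof}
Convergence in $Y$ and the bound on $u-U$ follow from \eqref{eq:recursion}.
The convergence is uniform on $[\tau,T]\times\T^d$ for each $\tau>0$. Hence
$u$ is a bounded mild solution on $[\tau,T]$, and so it is smooth for $t>0$.

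By \eqref{eq:gk}, \eqref{eq:recursion} and summation by parts,
\[
U_m=U+\sum_{k=1}^{m-1}(\Theta_k-\Theta_{k+1})f_k+\Theta_mf_m
+\sum_{k=1}^{m-1}\bigl(z_k-\Theta_{k+1}z_k(0)\bigr)+z_m.
\]
There is $\sigma$ with $f\in H^{-\sigma}$, and $f_m\to f$ in that space. Thus
$\Theta_m(t)f_m\to0$ for $t>0$, and we obtain \eqref{eq:representation} with
$r=\sum_{k\ge1}(z_k-\Theta_{k+1}z_k(0))$. Each summand of $r$ is smooth,
vanishes at $t=0$, and has norm at most $4\delta_k$ in $Z$. This proves the
assertions on $r$.

The weights $\Theta_k-\Theta_{k+1}$ are nonnegative, with sum
$\Theta_1(t)\le1$. As $t\downarrow0$, each weight tends to $0$ and their sum
tends to $1$. This proves both assertions on $\bar f$. The choice
$X=H^{-\sigma}$ shows that $u$ has datum $u_0$.

At stage $k$ the two candidates for $U_k$ are at a positive distance
$\varrho_k$ in $Y$. Require in addition that $\delta_m\le2^{k-m}\varrho_k/3$
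for all $k<m$; these are finitely many conditions at stage $m$. Then
$\norm{u-U_k}Y\le\varrho_k/3$. Two runs that first make different choices at
stage $k$ have limits at distance at least $\varrho_k/3$. We obtain an
injection of $\{0,1\}^{\mathbb N}$ into the set of limits.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Existence and non-uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use the divergent gauge
\begin{equation}\label{eq:log-gauge}
\kappa(t)=(\log(e+1/t))^{-1/2}.
\end{equation}
Since $\kappa_j\sim(1+j)^{-1/2}$, we have $B_\kappa\hookrightarrow\Bes q$ for
every $q>2$. The heat semigroup is contractive and strongly continuous on
$E_q$. Choose $s_k\le2^{-k}$ with $\norm{f_k-f}{\Bes q}\le2^{-k}$, and run
the iteration with the standard amplitudes and with a sufficiently small
parameter in place of $\varepsilon$. Proposition~\ref{prop:limit}, with
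$X=\Bes q$, gives continuum many solutions that satisfy \eqref{eq:class},
\eqref{eq:main-besov} and \eqref{eq:main-sup}.

We turn to absolute convergence. By \eqref{eq:gk} and \eqref{eq:recursion},
$\sum_k\norm{g_k}{\Bes q}<\infty$. The fields $h_i$ at stage $k$ are
$Q_ig_k$, where the operators $Q_i$ of Lemma~\ref{lem:geometry} are bounded
on $\Bes q$. Summing Proposition~\ref{prop:stage}(b) over all stages gives
\[
\Pj\diver(u\otimes u)=H+\Pj\diver G,\qquad H\in L^1(0,T;\Bes q),\qquad
\sup_{0<s\le T}s^{3/4}\norm{G(s)}{L^\infty}<\infty.
\]
By \eqref{eq:heat-block} and \eqref{eq:dyadic-sum},
$\|e^{(t-s)\Delta}\Pj\diver G(s)\|_{\Bes1}\le C(t-s)^{-1/4}\norm{G(s)}{L^\infty}$,
which is integrable over $(0,t)$. So the integral in \eqref{eq:mild}
converges absolutely in $\Bes q$.

If $U=0$, take $T=1$. Then $\norm{u(1)}{L^\infty}$ is as small as we wish,
and \eqref{eq:small-data} continues $u$ to all $t\ge1$ with
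$\norm{u(t)}{L^\infty}\le Ce^{-t/2}\norm{u(1)}{L^\infty}$. This preserves
\eqref{eq:main-besov} and \eqref{eq:main-sup}.
\end{proof}

If $u_0$ is smooth, then $s_k\le2^{-k}$ implies
$\sum_k\norm{f_k-f}{L^\infty}<\infty$, so one run serves all $q>2$. If only
$u_0\in\Bes\infty$, take $U=0$ and $s_k=2^{-k}$. Then
$\norm{f_k}{\Bes\infty}\le\norm{u_0}{\Bes\infty}$, and
Proposition~\ref{prop:limit} still gives \eqref{eq:main-besov}. This
justifies the first remark of the introduction.

\subsection{Continuous selection}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}{\rm(a)}]
Take $T=1$ and the gauge \eqref{eq:log-gauge}. We denote the datum by
$f\in E_q$. Continuity in $f$ of a smooth function refers to the $C^\infty$
topology.

We first make a single step continuous. Fix a direction and $\delta>0$.
Suppose that the background $U$ and the amplitude $a$ are continuous in $f$,
and that $J_1:E_q\to\mathbb N$ is locally bounded. Cover $E_q$ by open sets
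$O_\alpha$ on which $J_1$, $\norm U{L^\infty_{t,x}}$ and $\norm a{C^{d+3}}$
are bounded. Choose $J_\alpha>\sup_{O_\alpha}J_1$ so that, for all
$f\in O_\alpha$ and all flat profiles of level $J_\alpha$,
Proposition~\ref{prop:step} applies and $K\beta\le\delta$ in
\eqref{eq:step-flat}. Fix one such profile $c^\alpha$. Let $(\chi_\alpha)$ be
a continuous, locally finite partition of unity subordinate to the cover, and
put
\[
c_j(f)=\Bigl(\sum_\alpha\chi_\alpha(f)(c_j^\alpha)^2\Bigr)^{1/2}.
\]
This is a flat profile of level $\min\{J_\alpha:\chi_\alpha(f)>0\}$. Hence
its level exceeds $J_1(f)$, and the left side of \eqref{eq:step-flat} is at
most $\delta$. Each $c_j$ is continuous, and locally in $f$ the supports lie
in a fixed finite set. So $\theta$ and $w$ are continuous in $f$. By
continuous dependence for classical solutions, so are $\wt U$ and $z$. The
largest index used is again a locally bounded function of $f$.

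Now put $U_0=z_0=0$, $f_0=0$, $f_k=e^{\Delta/k}f$ and
$\delta_k=2^{-k}\varepsilon$ with a small fixed $\varepsilon$. At stage $k$
define $g_k$ by \eqref{eq:gk}. Its standard amplitudes are continuous in $f$.
Apply the continuous step once in each direction, with these amplitudes, with
tolerance $\delta_k/D$, and with $J_1$ the largest index used before. We
obtain classical solutions, continuous in $f$, with
\[
U_k=U_{k-1}+\sum_i\theta_{k,i}Q_ig_k+z_k,\qquad
\norm{z_k}Z+\norm{U_k-U_{k-1}}Y\le\delta_k.
\]
Since $\sum_iQ_ig_k=g_k$, induction gives $U_k(0)=f_k+z_k(0)$. By
\eqref{eq:order}, $\theta_{k,i}(t)\in[0,1]$ is nonincreasing in $k$.
Summation by parts therefore bounds the $\Bes q$ norm of
$\sum_{m<k\le m'}\theta_{k,i}(f_k-f_{k-1})$ by
$\sup_{k>m}\norm{f_k-f_m}{\Bes q}$. It follows that, for $m'>m\ge1$,
\[
\sup_{0\le t\le1}\norm{U_{m'}(t)-U_m(t)}{\Bes q}
\le C\sup_{k\ge m}\norm{f_k-f}{\Bes q}+C\delta_m.
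\]
The right side tends to zero uniformly on compact subsets of $E_q$. Hence
$U_m$ converges in $C([0,1];E_q)$ to a limit $u$ with $u(0)=f$. The map
$f\mapsto u$ is continuous on compact sets, and so it is continuous.

The convergence also holds in $Y$, uniformly in $f$. Thus $u$ is a smooth
solution, $f\mapsto u(1)$ is continuous into $L^\infty$, and
$\norm{u(1)}{L^\infty}\le\varepsilon$. Continuing $u$ by
\eqref{eq:small-data} defines $\mathcal S(f)$.
\end{proof}

\subsection{Generic non-existence}

The argument combines Baire category with norm inflation at every smooth
datum. Inflation at the zero datum on $\mathbb R^d$ is due to
Wang~\cite{Wang}.

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}{\rm(b)}]
Let $\mathcal Z_n$ be the set of $u_0\in E_q$ that have a solution in
\eqref{eq:class} on $[0,1/n]$ with $\sup_t\norm{u(t)}{\Bes q}\le n$. It
suffices to show that each $\mathcal Z_n$ is nowhere dense.

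We first claim that for any classical solution $V$ on $[0,T]$ with $T<1/n$,
\begin{equation}\label{eq:closure}
V(0)\in\overline{\mathcal Z_n}\quad\Longrightarrow\quad\norm{V(T)}{\Bes q}\le n.
\end{equation}
Indeed, take solutions $u^m$ as in the definition of $\mathcal Z_n$ with
$u^m(0)\to V(0)$. Choose $0<\tau_m<1/n-T$ with $u^m(\tau_m)\to V(0)$ in
$\Bes q\hookrightarrow\Bes2$. The fields $u^m(\tau_m+\cdot)$ are classical
solutions on $[0,T]$. By Lemma~\ref{lem:stability},
$u^m(\tau_m+T)\to V(T)$ in $L^\infty$, hence in $\Bes q$. This proves
\eqref{eq:closure}.

Let $f$ be smooth and solenoidal, and let $\sigma>0$ be small. The
polynomials $P_L(y)=\sum_{m=1}^Lm^{-1}\sin(my)$ are bounded by an absolute
constant $C_0$. Put
\[
\eta=\frac{e_1+e_2}{\sqrt2},\qquad a=\sigma\bigl(1+C_0+P_L(x_1)\bigr)^{1/2},
\qquad\text{so that}\qquad h=\frac{\sigma^2}2P_L'(x_1)\,e_2.
\]
Then $\norm a{L^\infty}\le C\sigma\le\varepsilon_*$ for all $L$. For
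$2^{j+1}\le L$,
\[
e_2\cdot\dot\Delta_jh(0)=\frac{\sigma^2}2\sum_{m\ge1}\mathfrak m(2^{-j}me_1)
\ge C^{-1}\sigma^22^j.
\]
Since $q<\infty$, we can fix $L$ with $\norm{f-h}{\Bes q}>n+1$. Let $U$ be
the classical solution with datum $f-h$, and fix $0<T<1/n$ within its
lifespan such that $\norm{U(T)}{\Bes q}>n+1$.

Apply Proposition~\ref{prop:step} with the one-term profile $c_J=1$. The
solution $\wt U$ has datum $f+w(0)$. By \eqref{eq:w-block},
\eqref{eq:step-sup} and \eqref{eq:profile-bounds},
\[
\norm{w(0)}{\Bes1}\le C\sigma+K\beta,\qquad
\|\wt U(T)-U(T)\|_{L^\infty}\le K\beta.
\]
For large $J$, \eqref{eq:closure} shows that
$f+w(0)\notin\overline{\mathcal Z_n}$, and this datum lies within $C\sigma$
of $f$. Smooth fields are dense and $\sigma$ is arbitrarily small, so
$\overline{\mathcal Z_n}$ has empty interior.
\end{proof}

\subsection{The threshold}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
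For (a) we may assume $\varepsilon\le1$ and apply
Proposition~\ref{prop:limit} with $U=0$. The bound $\norm uY\le\varepsilon$
is \eqref{eq:time-bound}. If $u_0=0$, then $u=r$, and $\norm rZ\le\varepsilon$
is \eqref{eq:frequency-bound}.

In (b) we have $(\kappa_j)\in\ell^2$, and so $\kappa(t)\to0$ as
$t\downarrow0$. Under \eqref{eq:time-bound}, the Koch--Tataru norm of
Appendix~\ref{app:analysis} satisfies
\[
\norm u{\mathrm{KT}(\tau)}\le\varepsilon\sup_{t\le\tau}\kappa(t)
+C\varepsilon\Bigl(\int_0^\tau\kappa(t)^2\,\frac{dt}t\Bigr)^{1/2}
\longrightarrow0\qquad(\tau\downarrow0).
\]
By \eqref{eq:mild} and \eqref{eq:KT},
$\norm u{\mathrm{KT}(\tau)}\le C\norm u{\mathrm{KT}(\tau)}^2$. Hence $u=0$
for small times.

Under \eqref{eq:frequency-bound}, each block $\dot\Delta_ju(\tau)$ tends to
zero uniformly as $\tau\downarrow0$, since it involves finitely many Fourier
modes. Dominated convergence gives $u(\tau)\to0$ in $\Bes2$.
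Lemma~\ref{lem:stability}, applied to $u(\tau+\cdot)$ and $V=0$, gives $u=0$
on $(0,T/2]$. In both cases uniqueness of classical solutions completes the
proof.
\end{proof}

\subsection{Weak solutions}

To keep the $L^2_{t,x}$ norms bounded we concentrate the amplitudes in space,
in the spirit of \cite{BV,CL,CDP}.

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Let $u$ be a weak solution with datum $u_0$. In \eqref{eq:weak} take
$\psi=\chi(t)e^{t\Delta}\psi_0$, where $\chi\in C_c^\infty([0,T))$,
$\chi(0)=1$, and $\psi_0$ is smooth and solenoidal. The symmetric field
$R=\int_0^T\chi(t)e^{t\Delta}(u\otimes u)(t)\,dt$ is integrable, and
\[
|\langle u_0-\Pj\diver R,\psi_0\rangle|
\le\norm u{L^2_{t,x}}\|(\chi'+2\chi\Delta)e^{t\Delta}\psi_0\|_{L^2_{t,x}}
\le C_\chi\norm u{L^2_{t,x}}\norm{\psi_0}{\dot H^1}.
\]
So $u_0-\Pj\diver R\in\dot H^{-1}$, and $u_0\in\W$ by \eqref{eq:H-W}.

Conversely, let $u_0\in\W$. Then $f=u_0-U(0)\in\W$. The heat semigroup is
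strongly continuous on $L^1$, hence on $\W$, so we may decrease $s_k$ to have
$\norm{f_k-f}\W\le2^{-k}$. We change only the rule for the amplitudes in
Section~\ref{sec:iteration}.

At stage $k$, choose a smooth symmetric $R$ with $\Pj\diver R=g_k$ and
$\norm R{L^1}\le\norm{g_k}\W+\delta_k$. To find it, start from a nearly
optimal $R_0\in L^1$ and take
$R=e^{s\Delta}R_0+\mathcal R(g_k-e^{s\Delta}g_k)$ with $s$ small. Let $b_i$
be given by Lemma~\ref{lem:geometry} with $M=(|R|^2+\delta_k^2)^{1/2}$. Then
\[
g_k=\sum_i\Pj\diver(b_i^2\eta_i\otimes\eta_i),\qquad
\sum_i\norm{b_i}{L^2}^2\le C\bigl(\norm{g_k}\W+\delta_k\bigr).
\]
Choose $\rho\in C^\infty(\T)$ with $\norm\rho{L^2}=1$ and with support so
short that $\norm\rho{L^{4/3}}\sum_i\norm{b_i}{L^\infty}\le\delta_k$. For
$\nu\in\mathbb N$ put
\[
a_{k,i}(x)=b_i(x)\rho(\nu\xi_i\cdot x).
\]
Then $\sum_i\norm{a_{k,i}}{L^{4/3}}\le\delta_k$, and
$\norm{a_{k,i}}{L^2}\to\norm{b_i}{L^2}$ as $\nu\to\infty$.

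Write $\rho(\nu\xi_i\cdot x)^2-1=\partial_{\zeta_i}\Psi_i$, where $\Psi_i$ is
a periodic function of $\xi_i\cdot x$ of size $O(1/\nu)$. By
Lemma~\ref{lem:shear}, $\wt g_k-g_k$ equals $\Pj$ of a field that is bounded
uniformly in $\nu$. It also equals $\Pj\diver$ of a tensor of size
$O(1/\nu)$. Hence, uniformly in $j$,
\[
\|\dot\Delta_j(\wt g_k-g_k)\|_{L^\infty}=O(\min\{1,2^j/\nu\})=O(2^{j/2}\nu^{-1/2}),
\qquad\norm{\wt g_k-g_k}{\dot H^{-1}}=O(1/\nu).
\]
By \eqref{eq:gauge-lower} and \eqref{eq:H-W}, for large $\nu$ we have
\eqref{eq:admissible}, $\norm{\wt g_k-g_k}\W\le\delta_k$ and
$\norm{a_{k,i}}{L^2}\le2\norm{b_i}{L^2}$.
Proposition~\ref{prop:stage}(c) now gives
\[
\norm{z_k(0)}\W\le C\delta_k,\qquad
\norm{U_k}{L^2_{t,x}}^2\le\norm{U_{k-1}}{L^2_{t,x}}^2
+C\bigl(\norm{g_k}\W+\delta_k\bigr).
\]
The first bound and \eqref{eq:gk} imply $\sum_k\norm{g_k}\W<\infty$. By the
second bound and Fatou's lemma, $u\in L^2_{t,x}$. Testing the equation on
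$(\tau,T)$ and letting $\tau\downarrow0$ gives \eqref{eq:weak}. Apart from
absolute convergence in \eqref{eq:mild}, the proofs of
Theorems~\ref{thm:main} and~\ref{thm:threshold}(a) used only
Proposition~\ref{prop:limit} and \eqref{eq:small-data}, so they apply to
these solutions.
\end{proof}

\begin{remark}
The space $\W$ contains all solenoidal fields in $\dot H^{-1}$, and so all
those in $\mathrm{BMO}^{-1}$. It does not contain $E_q$ for $q>2$. Indeed, if
$\sum_{j\ge1}j^{-1/2}2^j\cos(2^jx_1)e_2$ were equal to $\Pj\diver R$ with
$R\in L^1$, then the average of $R_{21}$ over $x_2,\dots,x_d$ would be an
integrable function with a lacunary Fourier series whose coefficients are not
square-summable. This is impossible \cite[Chapter~V]{Zygmund}. So in
Theorem~\ref{thm:main} one cannot ask for square-integrable solutions for all
data.
\end{remark}

\appendix
\section{Geometric identities}\label{app:geometry}

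\begin{lemma}[Rank-one decomposition]\label{lem:geometry}
Let $D=d^2$. There are unit vectors $\eta_1,\dots,\eta_D$ and vectors
$\xi_i\in\mathbb Z^d$, with $\xi_i\cdot\eta_i=0$ and $1\le|\xi_i|\le\sqrt2$,
such that the following holds. If $R$ is a smooth symmetric matrix field and
$M>|R|$ is smooth, where $|R|$ is the Frobenius norm, then there are smooth
$b_i>0$ with
\[
b_i^2\le2M,\qquad\sum_ib_i^2\eta_i\otimes\eta_i=R+dM\,\Id.
\]
For smooth solenoidal $g$, the choice $R=\mathcal Rg$,
$M=1+\norm R{L^\infty}$ defines the \emph{standard amplitudes} of $g$. They
satisfy $\Pj\diver(b_i^2\eta_i\otimes\eta_i)=Q_ig$ and $\sum_iQ_ig=g$, where
the $Q_i$ are fixed linear operators that are bounded on every $\Bes q$.
\end{lemma}

\begin{proof}
For $1\le r\le d$ take $\eta=e_r$, any other coordinate vector as $\xi$, and
$b^2=M+R_{rr}$. For $r<s$ and both signs take $\eta=(e_r\pm e_s)/\sqrt2$,
$\xi=e_r\mp e_s$ and $b^2=M\pm R_{rs}$. The two terms belonging to $r<s$ add
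up to
\[
M(e_r\otimes e_r+e_s\otimes e_s)+R_{rs}(e_r\otimes e_s+e_s\otimes e_r),
\]
which gives the identity. Since $\Pj\diver(M\Id)=0$, it follows that
$\sum_i\Pj\diver(b_i^2\eta_i\otimes\eta_i)=\Pj\diver R$. For constant $M$,
each summand has the form $\pm\Pj\diver((\mathcal Rg)_{rs}\,\eta\otimes\eta)$.
This is a Fourier multiplier applied to $g$, whose symbol is smooth and
homogeneous of degree zero. Such a multiplier is bounded in $L^\infty$ on
each dyadic block, uniformly in the block.
\end{proof}

\begin{lemma}[Shear cancellation]\label{lem:shear}
Let $\eta,\zeta$ be orthonormal and $A=\eta\otimes\zeta-\zeta\otimes\eta$. If
$b,\Psi$ are smooth and $\Psi$ depends on $x$ only through $\zeta\cdot x$,
then
\[
\diver(b\,\partial_\zeta\Psi\,\eta\otimes\eta)
=(\partial_\eta b)(\partial_\zeta\Psi)\,\eta
=-\diver(\Psi\,\eta\otimes A\nabla b).
\]
\end{lemma}

\begin{proof}
The first equality holds because $\partial_\eta\Psi=0$. For the second, the
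field $A\nabla b=(\partial_\zeta b)\eta-(\partial_\eta b)\zeta$ is
divergence-free, and $\nabla\Psi=(\partial_\zeta\Psi)\zeta$.
\end{proof}

\section{Heat estimates and classical solutions}\label{app:analysis}

Summing separately over $4^jt\le1$ and $4^jt>1$ gives
\begin{equation}\label{eq:dyadic-sum}
\sum_{j\ge0}(4^jt)^\sigma e^{-4^jt}\le C_\sigma,\qquad\sigma>0,\quad t>0.
\end{equation}
The Oseen kernel bound, the spectral gap of $\T^d$ and the dyadic heat
estimate \cite[Chapter~2]{BCD} give, for some $\gamma>0$ and all $t>0$,
\begin{align}
\|e^{t\Delta}\Pj\diver G\|_{L^\infty}&\le Ct^{-1/2}e^{-3t/4}\norm G{L^\infty},
\label{eq:heat-div}\\
\|\dot\Delta_le^{t\Delta}\Pj\diver G\|_{L^\infty}
&\le C2^le^{-\gamma4^lt}\norm G{L^\infty}.\label{eq:heat-block}
\end{align}

We use the standard local theory of bounded mild solutions; see for instance
\cite[Section~4]{KNSS}. A bounded mild solution is smooth after its initial
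time. A smooth solenoidal datum has a unique classical solution, which
continues as long as it remains bounded. On a compact interval of existence,
classical solutions depend continuously on their data, both in $L^\infty$ and
in $C^\infty$.

For mean-zero $f$ we have
$\|e^{t\Delta}f\|_{L^\infty}\le Ce^{-3t/4}\norm f{L^\infty}$. By
\eqref{eq:heat-div}, the contraction principle applies in the norm
$\sup_{t\ge0}e^{t/2}\norm{u(t)}{L^\infty}$. Thus a smooth solenoidal datum
$f$ with $\norm f{L^\infty}$ sufficiently small has a global classical
solution with
\begin{equation}\label{eq:small-data}
\sup_{t\ge0}e^{t/2}\norm{u(t)}{L^\infty}\le C\norm f{L^\infty},
\end{equation}
and $f\mapsto u$ is Lipschitz in these norms.

Let $\mathcal B(u,v)(t)=\int_0^te^{(t-s)\Delta}\Pj\diver(u\otimes v)(s)\,ds$
and, for $0<\tau\le1$,
\[
\norm u{\mathrm{KT}(\tau)}=\sup_{0<t\le\tau}\sqrt t\,\norm{u(t)}{L^\infty}
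+\sup_{x\in\T^d,\ 0<r^2\le\tau}
\Bigl(r^{-d}\int_0^{r^2}\!\!\int_{B(x,r)}|u|^2\Bigr)^{1/2}.
\]
The estimates of Koch and Tataru~\cite{KT} and the embedding
$\Bes2\hookrightarrow\mathrm{BMO}^{-1}$ give, uniformly in $\tau$,
\begin{equation}\label{eq:KT}
\norm{\mathcal B(u,v)}{\mathrm{KT}(\tau)}
\le C\norm u{\mathrm{KT}(\tau)}\norm v{\mathrm{KT}(\tau)},\qquad
\|e^{t\Delta}f\|_{\mathrm{KT}(\tau)}\le C\norm f{\Bes2}
\end{equation}
for mean-zero $f$. The periodic versions are written out in
\cite[Section~4.2]{CLY}, and the next lemma is a variant of the uniqueness
argument given there.

\begin{lemma}[Stability]\label{lem:stability}
Let $V$ and $V^m$ be classical solutions on $[0,T]$ with $V^m(0)\to V(0)$ in
$\Bes2$. Then $V^m(t)\to V(t)$ in $L^\infty$ for every $0<t\le T$.
\end{lemma}

\begin{proof}
The function $y_m(\tau)=\norm{V^m-V}{\mathrm{KT}(\tau)}$ is continuous and
tends to zero as $\tau\downarrow0$. Also
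$\norm V{\mathrm{KT}(\tau)}\le C\sqrt\tau\norm V{L^\infty_{t,x}}$. By
\eqref{eq:KT} there is therefore $\tau_0>0$, independent of $m$, such that
\[
y_m(\tau)\le C\norm{V^m(0)-V(0)}{\Bes2}+\tfrac12y_m(\tau)+Cy_m(\tau)^2,
\qquad0<\tau\le\tau_0.
\]
For large $m$, continuity in $\tau$ gives
$y_m(\tau_0)\le4C\norm{V^m(0)-V(0)}{\Bes2}$. This proves the claim for
$t\le\tau_0$. Continuous dependence in $L^\infty$ from time $\tau_0$ proves
it for later times.
\end{proof}

\end{document}
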